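\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newcounter{theoremcount}
\newcommand{\thrm}{\par\medskip\refstepcounter{theoremcount}{\bf Theorem \arabic{theoremcount}.} }
\newcounter{lemmacount}
\newcommand{\lemm}{\par\medskip\refstepcounter{lemmacount}{\bf Lemma \arabic{lemmacount}.} }
\newcommand{\proof}{\par\smallskip{\bf Proof.} }
\newcommand{\qed}{\hfill$\square$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathsf E}
\renewcommand{\P}{\mathsf P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\sL}{\mathsf L}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bJ}{\mathbf J}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}
\begin{center}
{\Large The Number Of Degrees Of Freedom Of Stationary Solutions Of The Stochastic Navier--Stokes Equation.}
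\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction.}

This paper concerns the dimension of the stationary regime of the randomly forced two-dimensional Navier--Stokes equation. We show that Kraichnan's count of degrees of freedom is attained, up to logarithmic factors, by the unique stationary solution of a suitably forced equation.

In \cite{ems,el} equations of this type were reduced to finite-dimensional equations with memory, and Bakhtin \cite{bak} gave general conditions under which an equation with memory has one stationary solution. Uniqueness there means uniqueness in law. It does not tell how much freedom the flow retains once the whole history of the force is known. This is the stochastic form of Kolmogorov's question, recorded in \cite{arn}, whether the dimension of the observed regime grows without bound with the Reynolds number.

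Kraichnan's theory \cite{kra} suggests about $(\chi/\nu^3)^{1/3}$ degrees of freedom per unit area, where $\nu$ is the viscosity and $\chi$ is the enstrophy injection rate. Upper bounds of this kind go back to Ruelle \cite{rue1} and to Constantin, Foias and Temam \cite{cft}. Liu \cite{liu} matched the latter, up to a logarithm, for the global attractor. His bound counts unstable directions of a steady flow and says nothing about typical trajectories. For typical trajectories, one positive Lyapunov exponent was obtained for Galerkin truncations in \cite{bbp,bp}. For the full equation, \cite{hpry} gives a negative lower bound on the top exponent, and \cite{lll,pr} prove unique ergodicity of the projective process. None of these works gives a growing number of positive exponents.

The rest of this section fixes the setting and states the theorem, which is proved in the second section.

Consider the flat torus whose wave vectors form the lattice $\Z p+\Z q$, where
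$$p=(1,0),\qquad q=(a,b),\qquad 0<a<1/2,\quad b>0,\quad a^2+b^2>1.$$
Assume that $a,b$ are algebraically independent over $\mathbb Q$. Up to similarity this covers almost every flat torus. Let $H$ be the space of real square integrable functions with zero mean, normed so that the functions $e_k=e^{ik\cdot x}$ are orthonormal. The vorticity solves
\begin{equation}\label{ns}
d\omega+u[\omega]\cdot\nabla\omega\,dt=(\nu\Delta\omega+f)\,dt+dW,\qquad u[\omega]=\nabla^\perp\Delta^{-1}\omega .
\end{equation}
The \emph{forcing} consists of two independent parts.

1. The \emph{noise} is $W=\sum_{k\ne0}\sigma_kW_k(t)e_k$. Here $W_k$ are standard complex Wiener processes, independent except for $W_{-k}=\overline{W_k}$. We require $\sigma_k=\sigma_{-k}\ge c|k|^{-\kappa}$ for some $c,\kappa>0$, and $\sum|k|^2\sigma_k^2<\infty$.

2. The \emph{stirring} $f$ acts on the lowest Fourier mode only. Take $\tau>0$ and finitely many smooth paths $[0,\tau]\to{\rm span}(\cos x_1,\sin x_1)$ vanishing near the endpoints. On each interval $[j\tau,(j+1)\tau]$ choose one of them, uniformly and independently. Call the resulting process $\bar\omega$ and put $f=\partial_t\bar\omega+\nu\bar\omega$. The case $f=0$ is included.

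A \emph{stationary solution} is a solution on the whole time axis whose joint law with $(f,dW)$ is invariant under the shift by $\tau$, and whose joint past with the forcing at each time $j\tau$ is independent of the subsequent forcing. If $J_{s,t}$ is the derivative of the flow along this solution, the Lyapunov exponents $\lambda_1\ge\lambda_2\ge\dots$ are defined by
$$\Sigma_m=\lambda_1+\dots+\lambda_m=\lim_{t\to\infty}t^{-1}\log\|\wedge^mJ_{0,t}\| .$$
Let $N_+$ be the number of positive exponents and $S_+$ their sum. Put
$$\chi=\sum_k\sigma_k^2,\qquad \cN=(\chi/\nu^3)^{1/3}.$$

\thrm {\it There is a constant $C$, depending only on the torus, such that the following holds whenever $\cN\ge C$.

{\rm 1.} For every forcing a stationary solution exists and is unique in law. It satisfies
$$N_+\le C\cN(\log\cN)^{1/3},\qquad S_+\le C\nu\cN^2(\log\cN)^{2/3}.$$
Almost surely, the conditional law of $\omega(0)$ given the entire forcing is not carried by any set of Hausdorff dimension less than $N_+$.

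{\rm 2.} For all such $\nu$ and $\chi$ there is a forcing for which
$$N_+\ge\cN(\log\cN)^{-50},\qquad S_+\ge\nu\cN^2(\log\cN)^{-50}.$$
In particular, for fixed $\chi$ and $\nu\to0$, its stationary solution has $\nu^{-1+o(1)}$ positive exponents, and its conditional law given the forcing has dimension at least $\nu^{-1+o(1)}$.}
\medskip

Part 2 is the main assertion, and its scope should be made clear. The forcing depends on $\nu$. Much of the noise acts near the dissipation scale, as does the force in \cite{liu}. The stirring is strong, fast and specially designed. It is not counted in $\chi$, since it does not change the difference between enstrophy and energy. The upper bounds are uniform in it, and without noise all solutions converge to the shear flow $\bar\omega$ by Marchioro's argument \cite{mar}. Nothing is claimed here about the square torus, or about lower bounds for one fixed forcing as $\nu\to0$.

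The proof of Part 2 has three steps. First, a Galerkin system whose Fourier phases are repeatedly randomized expands volumes of very high dimension. This is a rigorous instance of the error growth computed in closure theories \cite{lk}. Second, stirring the lowest mode can rotate the phases of the other modes almost at will, so that \eqref{ns} imitates this system on bounded time intervals. Here we borrow oscillating controls from \cite{as} and resonant averaging from \cite{km}. Third, the expansion persists for infinite time. This is not automatic, since exponents need not be lower semicontinuous (see \cite{fgq} for stability under noise added directly to a cocycle). We combine the Girsanov argument of \cite{ems,bak}, in the feedback form of \cite{gmr}, with Cartan's lemma and an induction on scales, as in localization theory \cite{bou}. The passage from exponents to dimension follows the idea of Ledrappier and Young \cite{ly}.

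\section{Proof of the main result.}

Replacing $\omega(t)$ by $\nu^{-1}\omega(t/\nu)$, we assume $\nu=1$. Write $G^2=\sum\sigma_k^2=\cN^3$. Lemmas 1--3 give Part 1. The three steps of Part 2 occupy Lemmas 4--5, 6--7 and 8--11.

Let $\|\cdot\|_s$ be the Sobolev norms and $B(v,w)=-\frac12(u[v]\cdot\nabla w+u[w]\cdot\nabla v)$. Then
\begin{gather}
2B(e_k,e_l)=(k\wedge l)(|l|^{-2}-|k|^{-2})e_{k+l},\label{coef}\\
\|B(v,w)\|_{-1}\le C\|v\|\|w\|_{1/2},\qquad \|B(v,w)\|_{-2}\le C\|v\|\|w\|.\label{bil}
\end{gather}
The only shortest wave vectors are $\pm p$. Let $\Pi_1$ project onto these modes, and put $w^\perp=w-\Pi_1w$. Let $\Gamma=1+\Delta^{-1}$, with symbol $\Gamma_k=1-|k|^{-2}$, and set
$$Q(w)=\la\Gamma w,w\ra,\qquad \|w\|_*^2=Q(w)+\|\Pi_1w\|^2 .$$
This norm is equivalent to that of $H$. Conservation of energy and enstrophy gives $\la B(w,w),\Gamma w\ra=0$. If $U=\Pi_1U$, then $2B(U,v)=-u[U]\cdot\nabla\Gamma v$, so
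\begin{equation}\label{skew}
\la B(U,v),\Gamma v\ra=0,\qquad \Pi_1B(U,v)=0 .
\end{equation}
Thus $\cL=2B(\bar\omega(t),\cdot)$ is skew for $\|\cdot\|_*$. The difference $w=\omega-\bar\omega$ equals $\omega$ at the times $j\tau$ and solves
\begin{equation}\label{weq}
dw=(\Delta w+\cL w+B(w,w))\,dt+dW .
\end{equation}

For a real or complex path $z$, let $J_{s,t}[z]$ be the propagator of $v'=\Delta v+\cL v+2B(z,v)$. It is compact for $t>s$, and $J=J[w]$. If a source $h$ is added to this equation, \eqref{bil} gives
\begin{equation}\label{energy}
\tfrac d{dt}\|v\|_*^2\le-c\|v\|_1^2+C\|z\|^4\|v\|_*^2+C\|h\|_{-1}^2 .
\end{equation}
Hence, on an interval of length $T$ where $\|z\|,\|z'\|\le R$,
\begin{equation}\label{prop}
\|J[z]\|\le Ce^{CR^4T},\qquad \|J[z]-J[z']\|\le Ce^{CR^4T}\|z-z'\|_{L^4_tH}.
\end{equation}
None of these constants depends on the stirring.

\lemm\label{apriori} {\it Let $R_0$ be large enough and $\|w(0)\|\le R_0$. For all $n,L,T\ge1$ and $l\in\mathbb N$, with constants independent of the stirring,
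\begin{gather*}
\sup_t\E\|w(t)\|^n\le C_n,\qquad \P\Big\{\sup_{t\le L}\|w(t)\|\ge R\Big\}\le C_nLR^{-n},\\
\P\{\|w(jT)\|>R_0\mbox{ for all integers }j\in[l,2l]\}\le Ce^{-cl}.
\end{gather*}}
\proof Fix the stirring. By It\^o's formula,
\begin{equation}\label{Q}
dQ=-2\la\Gamma\nabla w,\nabla w\ra\,dt+\sum\Gamma_k\sigma_k^2\,dt+2\la\Gamma w,dW\ra .
\end{equation}
By \eqref{skew} and \eqref{bil}, the drift of $y=\|\Pi_1w\|^2$ is at most $-y+CQ^2+C$. For large $C_1$, the function $V=1+y+C_1Q^2$ therefore has drift at most $-V+C$ and quadratic variation at most $CV^{3/2}dt$. So $V^n$ has drift at most $-V^n/2+C_n$. This gives the first bound, and optional stopping gives the second. It also gives $\E V(w(T))\le e^{-1/4}V(w(0))$ outside a large ball, and iteration gives the third. \qed

Existence follows by the Krylov--Bogolyubov argument. We recall the proof of uniqueness from \cite{gmr}. Let $P_\Lambda$ project onto $|k|^2\le\Lambda$. Given an ergodic stationary solution $w$ and another initial value, solve \eqref{weq} for $w'$ with the additional drift $-\Lambda P_\Lambda(w'-w)$. Then
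$$\tfrac d{dt}\|w'-w\|^2\le(C\|\omega\|^4-\Lambda)\|w'-w\|^2,$$
so the difference decays exponentially if $\Lambda$ is large. The additional drift has finite Cameron--Martin norm. By Girsanov's theorem the law of $w'$ is absolutely continuous with respect to that of the true solution. Thus any two ergodic stationary solutions have the same time averages. The argument applies to every multiple of $\tau$, so all the corresponding shifts are ergodic.

The next lemma is the trace estimate of \cite{cft}, carried out in the norm $\|\cdot\|_*$.

\lemm\label{trace} {\it For all $m\ge1$ we have $\Sigma_m\le-cm^2+CG\sqrt{m\log G}$, with constants depending only on the torus.}

\proof Let $v_1,\dots,v_m$ be $*$-orthonormal, and put $S=\sum\|v_i\|_1^2\ge cm^2$. Bessel's inequality for the modes $|k|\le G$ and the Cauchy--Schwarz inequality for the others give
$$\sup_x\sum_i|u[v_i](x)|^2\le C(\log G+S/G^2).$$
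By \eqref{skew}, neither $\cL$ nor $\Pi_1w$ contributes to the trace of the linearized operator on the span of the $v_i$. Polarization gives
$$|\la2B(w^\perp,v),\Gamma v\ra|=|\la B(v,v),\Gamma w^\perp\ra|\le\int|v|\,|u[v]|\,|\nabla\Gamma w^\perp| .$$
Also $\sum|\la B(w^\perp,v_i),\Pi_1v_i\ra|\le C\sqrt m\|w^\perp\|$. By Young's inequality the trace is therefore at most
$$-cS+C\|w^\perp\|_1\sqrt{m\log G}+Cm\|w^\perp\|_1^2/G^2 .$$
By \eqref{Q}, the time average of $\|w^\perp\|_1^2$ is at most $CG^2$. Liouville's formula completes the proof. \qed

Taking $m=N_+$ gives both upper bounds of the theorem.

\lemm\label{dim} {\it If $D=N_+\ge1$, then almost surely the conditional law $\mu$ of $w(0)$ given the forcing is not carried by a set of zero $D$-dimensional Hausdorff measure.}

\proof We push forward a $D$-dimensional disc created by the noise on $[0,\tau]$.

By the multiplicative ergodic theorem for compact operators \cite{rue2}, the vectors of $\wedge^DH$ that grow under $\wedge^DJ_{\tau,t}$ at a rate less than $\Sigma_D$ form a proper closed subspace. The derivative of $w(\tau)$ in a Cameron--Martin direction $h$ is $\int_0^\tau J_{s,\tau}h'(s)ds$. Letting $h'$ be a Fourier mode concentrated near $s=\tau$, we find countably many directions whose derivatives span a dense subspace. So there are orthonormal directions $h_1,\dots,h_D$ whose derivatives, with positive probability, have a wedge growing at rate $\Sigma_D$. We work on this event.

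Write $W=W'+\sum\zeta_ih_i$, where $\zeta$ has the standard Gaussian density $g$ and is independent of $W'$. Let $T$ be a large multiple of $\tau$. With all other randomness fixed, consider the smooth maps $\iota_j(\zeta)=w(\tau+jT)$. Then $\iota_j=\Phi_j\circ\iota_{j-1}$, where $\Phi_j$ is the flow over time $T$. By \eqref{energy}, there is a stationary sequence $M_j\ge1$ with $\E\log M_j<\infty$ that bounds the first two derivatives of $\Phi_j$ within distance $1/M_j$ of the trajectory.

Say that an immersion $\iota$ has \emph{size} $s\le1$ at $\zeta$ if there is a chart $\psi$, defined on the ball of radius $s^2$ in the tangent space $\mathcal T$ of the image, such that $\psi(0)=\zeta$,
$$\iota(\psi(x))=\iota(\zeta)+x+U(x),\qquad U\perp\mathcal T,\qquad \|U''\|\le1/s,$$
and $\log(g\circ\psi\,|\det\psi'|)$ is $s^{-2}$-Lipschitz. Size $s$ implies every smaller size.

Let $\alpha_j$ be the least singular value of $\Phi_j'$ on the tangent space of $\iota_{j-1}$, and $\beta_j$ the norm of the induced map of normal spaces. We claim that if $\iota_{j-1}$ has size $s_{j-1}$, then $\iota_j$ has size
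\begin{equation}\label{size}
s_j=s\min\Big(\frac{\alpha_j^2}{6(1+\beta_j)},\frac{\sqrt{\alpha_j}}2\Big),\qquad s=\min(\alpha_j,1)\min\Big(s_{j-1},\frac1{8DM_j}\Big).
\end{equation}
Drop the index, and let $F_1,F_2$ be the tangential and normal parts of $\Phi\circ\iota\circ\psi$ on the ball of radius $s^2$. The chain rule gives $\|F_1''\|\le2M/s$ and $\|F_2''\|\le(1+\beta)/s$. So $F_1$ is injective, $\|(F_1')^{-1}\|\le2/\alpha$, and its image contains the ball of radius $\alpha s^2/2$. The new graph function $F_2\circ F_1^{-1}$ has first derivative at most $2(1+\beta)s/\alpha$ and second derivative at most $6(1+\beta)/(\alpha^2s)$. The new Lipschitz constant is at most $\frac2\alpha(s^{-2}+\frac{4DM}{\alpha s})\le3/(\alpha s^2)$. This proves \eqref{size}.

Let $d_j\ge0$ be $\log\|\wedge^D\Phi_j'\|$ minus the logarithm of the volume expansion on the tangent space. Let $\mathsf s_i$ be the singular values of $\Phi_j'$. Then $\alpha_j\ge\mathsf s_De^{-d_j}$ and $\beta_j\le\mathsf s_{D+1}e^{d_j}$. By the subadditive ergodic theorem, the Ces\`aro limit of
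$$\eta_j=d_j+|\log\mathsf s_D-T\lambda_D|+\log^+\mathsf s_{D+1}$$
is $o(T)$. Put $X_j=-\log s_j\ge0$ and $Z_j=\log(8DM_j)$. From \eqref{size},
$$X_j\le X_{j-1}+Z_j\mathbf 1\{X_{j-1}<Z_j\}-T\lambda_D/2+4\eta_j+3 .$$
For large $T$, the lower Ces\`aro limit of $Z_j\mathbf 1\{X_{j-1}<Z_j\}$ is thus at least $2$. Choose $C_*$ with $\E Z_j\mathbf 1\{Z_j>C_*\}<1$. Then the indices with $X_j\le C_*$ have lower density at least $1/C_*$. Hence the events $A_j=\{X_j\le C_*\}$ have probability at least some $c>0$ for infinitely many $j$.

Put $r=e^{-2C_*}$, and fix a ball $O\subset H$ of radius $\eta<r/2$. Among the points $\zeta\in A_j\cap\iota_j^{-1}(O)$ choose a maximal family whose charts of radius $r/10$ have disjoint images in $\R^D$. The small chart of any other such point meets one of these. Its image under $\iota_j$ stays within $r/2$ of the centre of that one, so by connectedness it lies in the corresponding chart of radius $r$. The point itself then lies in the chart of radius $2\eta$. The density varies by a bounded factor on each chart. So $A_j\cap\iota_j^{-1}(O)$ has Gaussian measure at most $C\eta^D$.

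Now average over $w(0)$ and the remaining forcing on $[0,\tau]$, and shift time. The conditional law $\mu_j$ of $w(0)$ given the forcing on $[-jT,0]$ dominates a measure $\mu_j'$ that gives mass at most $C\eta^D$ to each ball of radius $\eta$. Its expected mass is at least $c$ for infinitely many $j$. By martingale convergence $\mu_j\to\mu$ weakly. With positive probability, a subsequence of $\mu_j'$ therefore converges to a nonzero measure $\mu'\le\mu$ with the same bound on balls.

This proves the assertion with positive probability. The flow is locally Lipschitz and carries $\mu$ to its time shifts, so failure at one time implies failure at all later times. Ergodicity gives probability one. \qed

Part 1 is proved. We now construct the Galerkin system. Put $k_1=q$, $k_2=p+q$, $k_3=-p-2q$. Fix a small $\eta_0>0$ depending on the torus, and for a large integer $N$ let
$$\cK_j=\{Nk_j+m_1p+m_2q:\ |m_1|,|m_2|\le\eta_0N\},\qquad \cK=\cK_1\cup\cK_2\cup\cK_3 .$$
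Let $E\subset H$ be spanned by the modes $\pm\cK$, and let $B_E=\Pi_EB(\Pi_E\cdot,\Pi_E\cdot)$. Up to an overall sign, three vectors of $\pm\cK$ sum to zero only if there is one in each $\cK_j$. Call such a triple a \emph{triad}. Each $k\in\cK$ belongs to at least $cN^2$ triads.

By \eqref{coef}, a triad $\{k,l,m\}$ contributes $c_k\bar z_l\bar z_m$ to the equation for the Fourier coefficient $z_k$, where
$$c_k=(l\wedge m)(|m|^{-2}-|l|^{-2}),\qquad c_k+c_l+c_m=0 .$$
For $k\in\cK_j$ we have $c_k=c_j^0+O(\eta_0)$. The constants $c_j^0$ are nonzero because $k_1,k_2,k_3$ have distinct lengths. Set
$$\ell=\log N,\qquad\theta=\ell^{-10},\qquad\tau=\theta^4N^{-2},\qquad A=N\theta^{-3},$$
so that $\tau NA=\theta$, and take $\sigma_k^2=2A^2|k|^2$ on $\pm\cK$. Choose the largest $N$ for which these variances sum to at most $G^2/2$. Distribute the rest of $G^2$ over the other modes in any permitted way. Then
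\begin{equation}\label{scales}
G\asymp N^3\ell^{30},\qquad \cN\asymp N^2\ell^{20}.
\end{equation}

On each interval $[j\tau,(j+1)\tau]$ draw independent phases $\varphi_k=-\varphi_{-k}$, $k\in\cK$, uniformly from $\{0,\frac\pi2,\pi,\frac{3\pi}2\}$. Let $\mathsf U e_k=e^{i\varphi_k}e_k$ and $B^\varphi=\mathsf U^{-1}B_E(\mathsf U\cdot,\mathsf U\cdot)$. The limit system is
\begin{equation}\label{lim}
d\bar w=(\Delta\bar w+B^\varphi(\bar w,\bar w))\,dt+dW .
\end{equation}
Its linearization $\bar J$ is the direct sum of a cocycle $J^E$ on $E$ and the heat semigroup on $E^\perp$. The field $B^\varphi$ preserves the norm and the volume. So the elliptic diffusion $x=\Pi_E\bar w$ has a unique stationary law, under which the $z_k$, $k\in\cK$, are independent complex Gaussians of variance $A^2$. Let $\bar\Sigma_m$ be the sum of the first $m$ exponents of $J^E$.

\lemm\label{kinetic} {\it For large $N$ and $d=\lfloor N^2\ell^{-2}\rfloor$ we have $\bar\Sigma_d\ge cN^4\ell^{18}$, where $c>0$ depends only on the torus.}

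\proof Give the modes $\pm\cK_j$ the weight $(c_j^0)^{-2}$ in the inner product of $E$. Adjoints, projections and volumes in this proof refer to this product. Let $x$ be stationary, and let $P$ be the projection onto a $d$-plane determined by the past. It suffices to show that the expected logarithm of its volume expansion during $[0,\tau]$ is at least $cd\theta^2$.

Put $|y|_\infty=\|\mathsf Uy\|_{L^\infty}$ and $\sL(y)=2B^\varphi(y,\cdot)$. Bernstein's inequalities and the $L^1$ bound for the Dirichlet kernel give, for $y,y'\in E$,
$$\|\sL(y)\|\le C|y|_\infty,\quad |B^\varphi(y,y')|_\infty\le C\ell^2|y|_\infty|y'|_\infty,\quad|\Delta y|_\infty\le CN^2|y|_\infty .$$
For $t\le\tau$, Gaussian bounds give $\tau|x(t)|_\infty=O(\theta\ell)$ and $\tau|\Pi_EW(t)|_\infty=O(\theta^3\ell)$ in every moment. Write $x=x(0)$. Inserting these bounds twice in \eqref{lim}, we get
$$\tau|x(t)-x|_\infty=O(\theta^2\ell^4),\qquad\tau|x(t)-x-tB^\varphi(x,x)|_\infty=O(\theta^3\ell^7).$$
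Outside an event of probability $O(\ell^{-100})$ it follows that
$$J^E_{0,\tau}=1+X+Y+o(\theta^2),\qquad X=\tau\sL(x),\quad Y=\tfrac12X^2+\tfrac12\tau^2\sL(B^\varphi(x,x)).$$
The exceptional event is negligible, because the absolute value of the logarithmic expansion never exceeds $Cd(\theta^4+\int_0^\tau|x(t)|_\infty dt)$. Expanding $\frac12\log\det$ of the Gram matrix, we find that the required expectation is
\begin{equation}\label{second}
\E\Big[{\rm tr}\,P\big(X+Y+\tfrac12X^*X\big)-\tfrac14\|P(X+X^*)P\|_{HS}^2\Big]+o(d\theta^2).
\end{equation}

Average first over the phases, with $x$ and $P$ fixed. In the Fourier basis, a triad gives $X$ the six entries
$$X_{k,-l}=\tau c_k\bar z_me^{-i(\varphi_k+\varphi_l+\varphi_m)}$$
and their conjugates $X_{-k,l}$. The phase factors of the triads and their conjugates are centred and mutually orthogonal. So $X$ has mean zero, and only products within one triad survive in the quadratic terms.

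The diagonal entry of the mean of $Y+\frac12X^*X$ at $\pm k$ is
$$\frac{\tau^2}2\sum_{\{k,l,m\}}\Big[c_kc_l|z_m|^2+c_kc_m|z_l|^2+(c_k^2+O(\eta_0))(|z_l|^2+|z_m|^2)\Big].$$
The first two terms come from $X^2$ and the last from $X^*X$. The summands are independent. Since $c_l+c_m=-c_k$, their means are $(c_k^2+O(\eta_0))A^2$. By Bernstein's large deviation bound, all diagonal entries are at least $c\theta^2$ outside an event of probability $O(N^{-10})$. They contribute at least $cd\theta^2$ to \eqref{second}.

Two modes lie in at most one common triad, and the off-diagonal entry at $(k,l)$ is $O(\tau^2|z_k||z_l|)$. The off-diagonal part has Hilbert--Schmidt norm $O(\tau^2\|x\|^2)$ and contributes $O(\sqrt d\,\theta^2)$.

Finally, orthogonality bounds the phase average of $\|PXP\|_{HS}^2$ by
$$C\tau^2\max_m|z_m|^2\sum_{k,l}P_{kk}P_{ll}=C\tau^2d^2\max_m|z_m|^2 .$$
Its expectation is $O(\theta^2d^2\ell/N^2)=o(d\theta^2)$. \qed

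From now on $N$ and the noise are fixed, and constants may depend on them.

\lemm\label{control} {\it {\rm (a)} Fix any phases and $T\in\tau\mathbb N$. For every $S\in SL(E)$, the operator $e^{T\Delta}S$ is a limit of propagators $J^E_{0,T}[g]$ along smooth paths $g$ in $E$ vanishing near the endpoints.

{\rm (b)} As $T\to\infty$ in $\tau\mathbb N$, $T^{-1}\log\|\wedge^mJ^E_{0,T}v\|\to\bar\Sigma_m$ in probability, uniformly over unit $v\in\wedge^mE$ and bounded sets of $x(0)$.}

\proof (a) We act only near time $0$, so after conjugation we may take $\varphi=0$. Call an operator attainable if it is a limit of such propagators over intervals of length tending to zero. Attainable operators form a closed semigroup. Short pulses give $\exp\sL(y)$ for all $y\in E$, hence the connected group that these generate. Let $\mathfrak g$ be its complexified Lie algebra.

For $k\in\cK$, the operator $\sL(e_k)$ is a direct sum over the triads $\{k,l,m\}$. The commutator with $[\sL(e_k),\sL(e_{-k})]$ multiplies the corresponding summand by
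$$2c_lc_m=2(k\wedge l)^2\,\frac{(|m|^2-|k|^2)(|k|^2-|l|^2)}{|k|^4|l|^2|m|^2}.$$
As a rational function of $a,b$, this fraction is in lowest terms. Indeed, $|k|^2,|l|^2,|m|^2$ are irreducible and correspond to the rank one tensors $k\otimes k$, $l\otimes l$, $m\otimes m$, whereas their differences have rank two. The denominator determines the directions of $l$ and $m$, hence the triad. By algebraic independence these eigenvalues are distinct. So each summand lies in $\mathfrak g$, as does its conjugate.

On the six-dimensional space of one triad use the Poisson bracket $\{z_k,\bar z_k\}=ic_k$. The summands are the Hamiltonian fields of $z_lz_m$, $\bar z_l\bar z_m$ and their permutations. The brackets
$$\{z_kz_l,\bar z_k\bar z_m\},\qquad\{z_l\bar z_m,z_lz_m\},\qquad\{z_l^2,\bar z_l^2\}$$
are nonzero multiples of $z_l\bar z_m$, $z_l^2$ and $|z_l|^2$. So the symplectic group of this space is attainable.

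The Hamiltonian field $X$ of ${\rm Re}\,z_k\,{\rm Re}\,z_l$ satisfies $X^2=X\Delta X=0$. Therefore
$$e^{sX}e^{t\Delta}e^{-sX}=\exp(t\Delta+ts[X,\Delta]).$$
Letting $t\to0$ with $ts$ fixed, we attain the one-parameter group generated by $[X,\Delta]$. This field is not symplectic, since $|k|\ne|l|$. As $\mathfrak{sp}_6$ is a maximal subalgebra of $\mathfrak{sl}_6$, the special linear group of each triad is attainable. The triads connect $\cK$, so these groups generate $SL(E)$.

(b) Fix $v\ne0$ and a typical $x(0)$. The vectors of $\wedge^mE$ that grow after time $\tau$ at a rate less than $\bar\Sigma_m$ are annihilated by some $\phi\ne0$, determined by $x(\tau)$ and the later forcing. Condition on these and on the first phases. By Girsanov's theorem, the path on $[0,\tau]$ then has a law equivalent to a Brownian bridge.

The function $\la\wedge^mJ^E_{0,\tau}[x]v,\phi\ra$ is analytic in the path. It is not identically zero, by (a) and the irreducibility of $\wedge^mE$ under $SL(E)$. A nonzero analytic function on a separable Banach space is almost everywhere nonzero for a Gaussian measure of full support \cite{bog}. So $v$ grows at rate $\bar\Sigma_m$ almost surely.

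Consider the Feller chain formed by $x(j\tau)$ and the direction of the image of $v$. Its expected logarithmic growth in one step is continuous and $O(1+\|x\|)$. By the above and the ergodic theorem, this function has integral $\tau\bar\Sigma_m$ against every stationary law of the chain. Along any sequence of bounded initial data and times $T\to\infty$, the occupation measures are tight, with bounded second moments. The martingale law of large numbers shows that their limits are stationary, and that the actual and expected increments have the same average. \qed

Next we design the stirring. For $k=(x,y)$ with $y\ne0$, put
$$\Omega_k=y^2\,\Gamma_k(\Gamma_{k+p}-\Gamma_{k-p}),$$
and put $\Omega_k=0$ on the axis $y=0$. This is an odd function of $k$.

\lemm\label{indep} {\it The numbers $\Omega_{mp+nq}$, $m\in\Z$, $n\ge1$, are linearly independent over $\mathbb Q$.}

\proof A finite rational relation $\sum c_{m,n}\Omega_{mp+nq}=0$ would hold identically in $a,b$. For $y>0$, the poles of $\Omega$ in the upper half-plane of $x$ are $1+iy$, $-1+iy$ and $iy$. Their residues are $y^2/(1+2iy)$, $y^2/(1-2iy)$ and minus the sum of these. Substitute $x=m+na$, $y=nb$, and take the residue at $a=-t+ib$ for rational $t$:
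$$\sum_{n:\,nt\in\Z}nb^2\Big(\frac{c_{nt+1,n}-c_{nt,n}}{1+2inb}+\frac{c_{nt-1,n}-c_{nt,n}}{1-2inb}\Big)=0 .$$
The poles in $b$ are distinct. So $c_{m+1,n}=c_{m,n}$ for all $m,n$, and all coefficients vanish. \qed

By Kronecker's theorem, the line $(\Theta\Omega_k)_k$, $\Theta\in\R$, is dense in the infinite torus of odd phase functions on the modes off the axis. Given $\varphi$, consider the following probability law on that torus. On $\cK$ the phase is $\varphi_k+k\cdot y$, where $y$ is one uniform point of the physical torus. The remaining phases are independent and uniform.

If $k+l+m=0$ and these vectors are not collinear, the product of their three phase factors has mean $e^{i(\varphi_k+\varphi_l+\varphi_m)}$ when all lie in $\pm\cK$, and mean zero otherwise. The variable $y$ removes the triples with one vector on the axis.

By density, there are smooth $1$-periodic functions $\vartheta_n$, vanishing near $0$, such that the distribution of $(\vartheta_n(t)\Omega_k)_k$ over a period converges to this law. On $[0,\tau]$ put $\Theta_n(t)=\vartheta_n(nt/\tau)$ and $\cR_n(t)e_k=e^{i\Theta_n(t)\Omega_k}e_k$. Then
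\begin{equation}\label{weak}
\cR_n^{-1}B(\cR_ne_k,\cR_ne_l)\to B^\varphi(e_k,e_l)\quad\mbox{weakly in time.}
\end{equation}
Choose $\eps=\eps_n$ so that $\eps(1+\sup|\Theta_n'|)\to0$. The $n$-th stirring consists of the paths
$$\bar\omega(t)=2\eps^{-1}\Theta_n'(t)\cos\big(x_1+\eps^{-2}\Theta_n(t)\big),$$
one for each $\varphi$. Note that $\cR_n=1$ at the multiples of $\tau$.

\lemm\label{aver} {\it Fix $T\in\tau\mathbb N$ and the phases on $[0,T]$. As $n\to\infty$:

{\rm (a)} For each $k$ there are paths $e_k^\pm(t)=\cR_n(t)e_k+o(1)$, in a fixed finite-dimensional space of trigonometric polynomials, with $(\partial_t-\cL)e_k^+=o(1)$ and $(\partial_t+\cL^*)e_k^-=o(1)$ uniformly in $t$.

{\rm (b)} If $z_n$ is bounded in $L^\infty(0,T;H)$ and $\cR_n^{-1}z_n\to z$ in $L^2(0,T;H)$, then $J_{0,T}[z_n]\to\bar J_{0,T}[z]$ in operator norm.

{\rm (c)} Solutions $w_n$ of \eqref{weq} with $\|w_n(0)\|\le R_0$ can be realized, along a subsequence, together with a solution $\bar w$ of \eqref{lim} with $\|\bar w(0)\|\le R_0$, so that almost surely $\sup_{n,t}\|w_n(t)\|<\infty$ and $\cR_n^{-1}w_n(t)\to\bar w(t)$ in $H$ for every $t\in(0,T]$.}

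\proof (a) Put $\psi=\eps^{-2}\Theta_n$. By \eqref{coef}, $\cL=\eps\psi'\mathsf M(\psi)$, where
$$\mathsf M(\psi)=e^{i\psi}\mathsf M_++e^{-i\psi}\mathsf M_-,\qquad\mathsf M_\pm e_k=\mp(p\wedge k)\Gamma_ke_{k\pm p}.$$
Let $a_1(\psi)=-i(e^{i\psi}\mathsf M_+-e^{-i\psi}\mathsf M_-)e_k$, so that $a_1'=\mathsf Me_k$. The mean of $\mathsf Ma_1$ over $\psi$ is $-i[\mathsf M_-,\mathsf M_+]e_k=i\Omega_ke_k$. Hence $a_2'=\mathsf Ma_1-i\Omega_ke_k$ has a periodic solution. Take
$$e_k^+=e^{i\Theta_n\Omega_k}\big(e_k+\eps a_1(\psi)+\eps^2a_2(\psi)\big).$$
The residual is $O(\eps^3|\psi'|)=O(\eps|\Theta_n'|)$. Replacing $\mathsf M_\pm$ by $-\mathsf M_\mp^*$ leaves the commutator unchanged and gives $e_k^-$.

(b) Since $\bar J_{0,T}$ is compact, it suffices to show that $v_n(0)\rightharpoonup v(0)$ implies $v_n(T)\to v(T)$ for the corresponding solutions. By \eqref{energy}, $\tilde v_n=\cR_n^{-1}v_n$ is bounded in $L^\infty H\cap L^2H^1$. Testing against $e_k^-$ gives
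\begin{equation}\label{test}
\la\tilde v_n(t)-\tilde v_n(0),e_k\ra=\int_0^t\la\Delta v_n+2B(z_n,v_n),\cR_ne_k\ra\,ds+o(1).
\end{equation}
Along a subsequence every Fourier coefficient therefore converges uniformly, and $\tilde v_n$ converges in $L^2H$. By \eqref{bil} and \eqref{weak} the limit is $v$.

We may assume strong convergence at almost every time $t_0$. By \eqref{energy}, $\|v_n(T)\|_*\le e^{C(T-t_0)}\|\tilde v_n(t_0)\|_*$. Letting $n\to\infty$ and then $t_0\uparrow T$ gives $\limsup\|v_n(T)\|_*\le\|v(T)\|_*$, which proves strong convergence.

(c) By Lemma \ref{apriori} and \eqref{Q}, the norms of $w_n$ in $L^\infty H\cap L^2H^1$ are tight. The analogue of \eqref{test} contains $\int\cR_n^{-1}dW$, which has the law of $W$, and its error tends to zero in probability. So the Fourier coefficients of $\cR_n^{-1}w_n$ are tight in $C[0,T]$. The martingales in \eqref{Q} are also tight there. Apply Skorokhod's theorem to all these objects jointly. As in (b), the limit solves \eqref{lim}, which has pathwise uniqueness.

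By \eqref{Q}, $Q(w_n(t))-Q(w_n(t_0))$ is at most $C(t-t_0)$ plus an increment of a uniformly convergent sequence of continuous functions. Strong convergence follows as in (b). \qed

It remains to pass to infinite time. Let $D$ now be the number of positive exponents of $J^E$, and $\Sigma=\bar\Sigma_D$ their sum. By Lemma \ref{kinetic}, $\Sigma>1$. Also $D<\dim E$, since the sum of all the exponents is negative.

Let $\Pi$ be the orthogonal projection of $\wedge^DH$ onto $\wedge^DE$. Fix a unit vector $\mathbf e\in\wedge^DE$, and define the cone
$$\cC=\{v\in\wedge^DH:\ \|v\|\le2\|\Pi v\|\}.$$
For constants $R_0$ and $T\in\tau\mathbb N$ to be chosen, set
$$\bJ_{i,j}=\wedge^DJ_{iT,jT},\quad\bA_j=\bJ_{j-1,j},\quad\gamma=(\Sigma-\tfrac12)T,\quad\gamma_k=\gamma+2^{-k-2}T .$$
Call the $j$-th block \emph{regular} if
$$\|w(jT)\|\le R_0,\qquad\|(1-\Pi)\bA_j\|\le\tfrac12e^\gamma,\qquad\|\bA_j(1-\Pi)\|\le\tfrac12e^\gamma .$$
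Let $\pi_j=0$ for regular blocks and $\pi_j=\log^+\|\bA_j\|$ for the others. Put
$$P_k(r,s)=\sum_{r<j\le s}(\gamma_k+\pi_j).$$
For a vector $v(j)=\bJ_{r_0,j}v$ started at block time $r_0$, define its \emph{records of level} $k$ by
$$r_{i+1}=\min\{j>r_i:\ \|v(j)\|\ge e^{P_k(r_i,j)}\|v(r_i)\|\}.$$
A block $j$ ending in a record expands the vector by at least $e^{\gamma+\pi_j}$. It is therefore regular. Consequently, \emph{at every new record $\|w\|\le R_0$ and the vector lies in $\cC$.}

\lemm\label{initial} {\it One can choose $R_0$ and $T$ with the following property. For all large $l$ and all $n\ge n(l)$, uniformly in $\|w(0)\|\le R_0$, the level $0$ records of $\mathbf e$ started at $0$ satisfy
$$\P\{r_{i+1}-r_i\le l\mbox{ whenever }r_i\le l^2\}\ge1-l^{-40}.$$}
\proof Consider first the limit system. Define $\bar\pi_j$ as $\pi_j$, but with strict inequalities in the definition of regularity. Put
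$$X_j=\Big(T\Sigma-\log\frac{\|\mathbf e(j)\|}{\|\mathbf e(j-1)\|}\Big)^++\bar\pi_j\le C\int_{(j-1)T}^{jT}(1+\|\bar w\|)\,dt .$$
The operator $\wedge^D\bar J_{0,T}$ commutes with $\Pi$. On $\ker\Pi$ its norm is at most $\max_{i\ge1}e^{-iT}\|\wedge^{D-i}J^E_{0,T}\|$, which has growth rate at most $\Sigma-1$.

By Lemma \ref{control}(b), on each bounded set of initial data the probability of an irregular block is at most $CR_0^{-2}+o(1)$ as $T\to\infty$. Likewise $\E X_1/T\le C/R_0+o(1)$, with $C$ independent of the set. For all initial data, $\E X_1\le CT(1+\|\bar w(0)\|)$. Given $\eta>0$, we can thus choose $R_0$ and then $T\ge1$ so that
$$\E(X_{j+1}\mid\mathcal F_{jT})\le\eta T(1+Y_j),\qquad Y_j=\|\bar w(jT)\|^2 .$$
Moreover $\E(Y_{j+1}\mid\mathcal F_{jT})\le\frac12Y_j+C$, with $C$ independent of $R_0,T$. All moments of $X_j$ and $Y_j$ are bounded in $j$. Apply Burkholder's inequality to the two sequences of martingale differences. The sum of any $l$ consecutive $X_j$ is at most $C\eta Tl$, with probability $1-O(l^{-50})$.

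Take $C\eta<1/4$. With probability $1-O(l^{-48})$, for all $r\le l^2$,
$$\log\frac{\|\mathbf e(r+l)\|}{\|\mathbf e(r)\|}>\gamma_0l+\sum_{r<j\le r+l}\bar\pi_j .$$
Only finitely many blocks are involved. For any sequence of initial data, Lemma \ref{aver} gives a subsequence and a coupling in which the block operators converge and $\limsup_n\pi_j\le\bar\pi_j$. The strict inequalities persist for large $n$, and they imply the assertion. \qed

Fix these $R_0$ and $T$. From here on time is counted in blocks, so that $j$ stands for $jT$. Constants may depend on $R_0,T$, but not on $n$.

\lemm\label{steer} {\it There are constants $m$, $C$ and $K\ge10$ with the following property. For all large $n$ and any phases on a block, there are smooth real paths $g_1,\dots,g_m$, vanishing at its ends, such that $\|g_i\|_1+\|g_i'-\cL g_i\|\le C$ and the operators $\bB_i=\wedge^DJ[g_i]$ satisfy
$$\|(1-\Pi)\bB_i\|\le K/10,\qquad\max_i|\la\bB_iv,\phi\ra|\ge K\|v\|\|\phi\|\quad(v,\phi\in\cC).$$}
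\proof Let $\mathbf e_\alpha$ be the orthonormal basis of $\wedge^DE$ made of wedges of sines and cosines. For each pair $\alpha,\beta$, take a diagonal element of $SL(E)$ that multiplies the $D$ axes of $\beta$ by $e^s$ and contracts the others. Follow it by a signed permutation of determinant one taking $\beta$ to $\alpha$. Extend the product $S$ by the identity on $E^\perp$.

As $s\to\infty$, $e^{-Ds}\wedge^D(e^{T\Delta}S)$ converges in norm to a nonzero multiple of $\la\cdot,\mathbf e_\beta\ra\mathbf e_\alpha$. For large $s$ and $K=ce^{Ds}$, the operators $\wedge^D(e^{T\Delta}S)$ therefore satisfy both inequalities with room to spare. Approximate them by Lemma \ref{control}(a), using paths $\sum\bar g_k(t)e_k$. Then replace $e_k$ by $e_k^+(t)$ and apply Lemma \ref{aver}(a),(b). There are only finitely many choices of phases. \qed

Call a pair of integers $s<t$ \emph{good} if
$$\|\bJ_{j,t}\|\le\|\bJ_{s,t}\|\quad(s\le j\le t),\qquad\|\bJ_{s,t}\Pi\|\ge\tfrac12\|\bJ_{s,t}\| .$$
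The next lemma is the key estimate. A vector of the cone can be joined to a later good pair, with a logarithmic loss nearly proportional to the gap, whatever happens in between.

\lemm\label{splice} {\it Let $L$ be large and $R=L^{1/100}$. Let $\|w(0)\|\le R_0$, let $0\le r<s<t\le L$ be integers, and let $v\in\cC$ be a unit vector determined by the past at time $r$. Uniformly in the values of $n$ allowed by Lemma \ref{steer}, the event
$$\mathcal B=\big\{(s,t)\mbox{ is good and }\|\bJ_{r,t}v\|<e^{-(s-r)R^{12}}\|\bJ_{s,t}\|\big\}$$
has probability at most $L^{-30}$.}

\proof Condition on the stirring. We embed $w$ in a holomorphic family $w^\zeta$. Small real $\zeta$ will hardly change its law, while some integer $\zeta$ will make the junction without loss. Put $\Lambda=\exp R^5$, and let $t_R$ be the first time when $\|w\|\ge R$.

First define a target path $g$ on $[r,s-1]$. Solve \eqref{weq} from $w(r)$ with the additional drift $-\Lambda P_\Lambda(\,\cdot\,-g)$, and transport $v$ by $\wedge^DJ[\,\cdot\,]$ along this solution. At the start of each block, take for $g$ the path $g_i$ whose operator $\bB_i$ expands the current vector most. Let $g^j$ equal $g$ on $[r,s-1]$ and $g_j$ on $[s-1,s]$. All these paths are adapted.

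Choose real polynomials $p_j$ with $p_j(0)=0$ and $p_j(i)=\delta_{ij}$ for $1\le i,j\le m$. For complex $|\zeta|<8m$, put $w^\zeta=w+\rho$, where $\rho=0$ up to time $r$ and
$$\rho'=(\Delta+\cL-\Lambda P_\Lambda)\rho+2B(w,\rho)+B(\rho,\rho)+\Lambda\mathbf 1_{[r,s]}\sum_jp_j(\zeta)P_\Lambda(g^j-w).$$
Since $\|\rho\|_1^2+\Lambda\|P_\Lambda\rho\|^2\ge\Lambda\|\rho\|^2$, before $t_R$ we have
$$\tfrac d{dt}\|\rho\|_*^2\le-\big(c\Lambda-C(R+\|\rho\|)^4\big)\|\rho\|_*^2+C\Lambda R^2|\zeta|^2\mathbf 1_{[r,s]} .$$
So $\rho$ exists up to $t_R$, depends holomorphically on $\zeta$, and satisfies
\begin{equation}\label{rho}
\|\rho(t')\|\le CR|\zeta|e^{-c\Lambda(t'-s)^+}.
\end{equation}

For real $\zeta$, the path $w^\zeta$ solves \eqref{weq} up to $t\wedge t_R$ with noise $W^\zeta=W+\int h$. The shift $h$ is adapted, vanishes outside $[r,t\wedge t_R]$, lies in the range of $P_\Lambda$, and satisfies $\|h\|\le C\Lambda R|\zeta|$. Put $\delta=\exp(-R^6)$. Girsanov's theorem and Pinsker's inequality give, for $0\le\zeta\le\delta$,
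\begin{equation}\label{girs}
\P\{W\in\mathcal B\}\le\P\{W^\zeta\in\mathcal B\}+C\delta\Lambda^{1+\kappa/2}R\sqrt L .
\end{equation}

For $\zeta=j$, the additional drift on $[r,s]$ is exactly $-\Lambda P_\Lambda y$, where $y=w^j-g^j$. By It\^o's formula, \eqref{bil} and \eqref{rho}, the drift of $\|y\|_*^2$ before $t_R$ is at most $-c\Lambda\|y\|^2+CR^2$. Let $\mathcal E$ be the event that $t_R>t$ and $\int_r^s\|w^j-g^j\|^2\le\Lambda^{-1/2}$ for all $j$. By Chebyshev's inequality and Lemma \ref{apriori}, $\P(\mathcal E)\ge1-L^{-31}$.

Fix a realization in $\mathcal E$, and write $\bA^\zeta,\bJ^\zeta$ for the operators along $w^\zeta$. By \eqref{prop}, for $\zeta=j$ each block operator in $[r,s]$ is within $e^{CR^4}\Lambda^{-1/8}\le1$ of the corresponding $\bB_i$. By Lemma \ref{steer} and induction on the blocks,
$$v'=\bJ^j_{r,s-1}v\in\cC,\qquad\|v'\|\ge1 .$$
This vector does not depend on $j$.

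Suppose that $W^{\zeta_0}\in\mathcal B$ for some $\zeta_0\in[0,\delta]$, and put $M=\|\bJ^{\zeta_0}_{s,t}\|$. For every $\zeta$,
$$\bJ^\zeta_{s,t}-\bJ^{\zeta_0}_{s,t}=\sum_{s<i\le t}\bJ^{\zeta_0}_{i,t}\big(\bA_i^\zeta-\bA_i^{\zeta_0}\big)\bJ^\zeta_{s,i-1}.$$
The first condition of goodness, \eqref{prop} and \eqref{rho} imply
\begin{equation}\label{future}
\|\bJ^\zeta_{s,t}-\bJ^{\zeta_0}_{s,t}\|\le M\Lambda^{-1/4}\sum_{i\ge0}e^{CR^4(i+1)-c\Lambda i}\le M\Lambda^{-1/5}.
\end{equation}
Thus the holomorphic function $F(\zeta)=M^{-1}\bJ^\zeta_{r,t}v$ satisfies $\|F\|\le e^U$, where $U=CR^4(s-r)$.

By the second condition of goodness, there is a unit vector $\psi$ such that $\phi=(\bJ^{\zeta_0}_{s,t})^*\psi$ has $\|\Pi\phi\|\ge M/2$. In particular $\phi\in\cC$. Lemma \ref{steer} provides $j$ with $|\la\bA^j_sv',\phi\ra|\ge4M\|v'\|$. Since $\|\bA_s^j\|\le C$, \eqref{future} gives $\|F(j)\|\ge1$.

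We use Cartan's lemma \cite{lev} in the following form. If $F_0$ is holomorphic in $|\zeta|<8m$, $|F_0|\le e^U$ with $U\ge1$, and $|F_0(j)|\ge1$ for some $1\le j\le m$, then
$${\rm Leb}\{\zeta\in[0,1]:\ |F_0(\zeta)|\le e^{-u}\}\le Ce^{-cu/U}.$$
Apply it to the component of $F$ along $F(j)$. By \eqref{future}, $W^\zeta\in\mathcal B$ implies $\|F(\zeta)\|\le2e^{-(s-r)R^{12}}$. So on $\mathcal E$ the set of such $\zeta\in[0,\delta]$ has measure at most $Ce^{-cR^8}$. This bound is trivial if no $\zeta_0$ exists.

Averaging \eqref{girs} over $[0,\delta]$, we obtain
$$\P(\mathcal B)\le L^{-31}+C\delta^{-1}e^{-cR^8}+C\delta\Lambda^{1+\kappa/2}R\sqrt L\le L^{-30}.$$
\qed

\lemm\label{scale} {\it For all large $n$, the exponents of \eqref{ns} satisfy $\Sigma_D\ge\Sigma-\frac12$.}

\proof Take $L_0$ large, then $n$ large, and let $L_{k+1}=\lceil L_k^{3/2}\rceil$. Let $q_k$ be the supremum, over $\|w(0)\|\le R_0$ and unit $v\in\cC$, of the probability that $v$ has no record of level $k$ in $[1,L_k]$. We show that $q_k\le L_k^{-4}$ for $k\ge1$.

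Write $l=L_k$, $L=L_{k+1}$, $R=L^{1/100}$. For large $L_0$ we have $\gamma_k-\gamma_{k+1}\ge1/R$. Let $r_0$ be the first integer time $\ge l$ with $\|w\|\le R_0$. Start a second vector $\mathbf e$ at $r_0$, and let $r_i$ be its records of level $k$. Let $\mathcal G$ be the event that $r_0\le2l$ and $r_{i+1}-r_i\le l$ whenever $r_i\le L$.

Discard the event that $\|w\|$ reaches $R$ before time $L$. Also discard all the events of Lemma \ref{splice}, for $v$ at time $0$ and for the direction of $\mathbf e(r)$ whenever $r$ is one of the $r_i$. Their total probability is at most $L^{-20}$, and off them $\pi_j\le CR^4$. We claim that on the rest of $\mathcal G$ the vector $v$ has a record of level $k+1$ by time $L$.

Choose a record $t=r_i\in(L-l,L]$, and let $s\in[r_0,t]$ maximize
$$\Psi(j)=\log\|\bJ_{j,t}\|-P_{k+1}(j,t).$$
The growth of $\mathbf e$ gives $\Psi(s)\ge\Psi(r_0)\ge L/(2R)$. Since $\Psi(t)=0$, we have $s<t$. Maximality gives the first condition of goodness, and also
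$$\|\bJ_{s,t}\|\ge e^{\gamma+\pi_{s+1}}\|\bJ_{s+1,t}\| .$$
So block $s+1$ is regular and $\|\bJ_{s,t}(1-\Pi)\|\le\frac12\|\bJ_{s,t}\|$. Thus $(s,t)$ is good.

We next show that $s$ is early. If $s>r_0$, let $r$ be the last $r_i$ before $s$, so that $s-r\le l$. Joining $\mathbf e(r)$ to $(s,t)$ by Lemma \ref{splice} gives
$$\Psi(r_0)\ge(r-r_0)/R+\Psi(s)-2lR^{12}.$$
By maximality $r-r_0\le2lR^{13}$. In every case, then, $s\le3lR^{13}$.

Now join $v$ to $(s,t)$:
$$\log\|\bJ_{0,t}v\|-P_{k+1}(0,t)\ge\Psi(s)-2sR^{12}\ge L/(2R)-6lR^{25}>0 .$$
This proves the claim.

If $v$ has no record of level $k+1$ by time $L$, it has none of level $k$ by time $l$. The latter event is determined by time $r_0$. By the strong Markov property and Lemma \ref{apriori},
$$q_{k+1}\le L^{-20}+Ce^{-cl}+q_k\tilde q_k .$$
Here $\tilde q_k$ bounds the conditional probability of a gap longer than $l$ for $\mathbf e$. Lemma \ref{initial} gives $\tilde q_0\le L_0^{-40}$, and so $q_1\le L_1^{-4}$. For $k\ge1$, restarting at each record gives $\tilde q_k\le(L+1)q_k$. Then $q_k\tilde q_k\le2l^{-13/2}$, which closes the induction.

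Hence from any $\|w(0)\|\le R_0$ and unit $v\in\cC$ there is almost surely a record with $\gamma$ in place of $\gamma_k$. At that time the same two conditions hold again, so there are infinitely many such records. Therefore $\limsup j^{-1}\log\|\bJ_{0,j}\|\ge\gamma$ almost surely. The ball $\|w\|\le R_0$ has positive stationary measure by Lemma \ref{apriori}, and the lemma follows. \qed

To finish, take such an $n$. Lemmas \ref{kinetic} and \ref{scale} and \eqref{scales} give
$$S_+\ge\Sigma_D\ge\bar\Sigma_d-\tfrac12\ge cN^4\ell^{18}\ge c\,\cN^2\ell^{-22}.$$
By Lemma \ref{trace}, $S_+\le CG\sqrt{N_+\log G}$. So
$$N_+\ge cN^2\ell^{-25}\ge c\,\cN\ell^{-45}.$$
These last constants depend only on the torus, and $\ell\asymp\log\cN$. Part 2 follows for large $\cN$, and the theorem is proved.

\end{document}
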